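# The functions that act by composition on fractional Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the functions $f$ for which $g\mapsto f\circ g$ maps the Triebel–Lizorkin space $F^s_{p,q}(\mathbb R^n)$, or its intersection with $L^\infty$, into itself. This is done for all $n\ge1$, $s>1$, $1\le p<\infty$ and $1\le q\le\infty$ with $(s,p)\ne(2,1)$. The condition is that $f'$ be a pointwise multiplier of $F^{s-1}_{p,q}(\mathbb R)$, in a local, uniform or dilation-uniform sense. This completes the solution of the composition problem for $W^{s,p}(\mathbb R^n)$ and $H^{s,p}(\mathbb R^n)$, and proves the Triebel–Lizorkin case of a conjecture of Bourdaud and Sickel. For Besov spaces we find the exact range in which that conjecture holds, and give counterexamples outside it.

## 1. Introduction

All functions are real valued. A Borel function $f:\mathbb R\to\mathbb R$ *acts* on a space $E$ if $f\circ g\in E$ for every $g\in E$. Throughout,
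$$1\le p<\infty,\qquad 1\le q\le\infty,\qquad F^s=F^s_{p,q},\qquad B^s=B^s_{p,q}.$$
Recall that $W^{s,p}=F^s_{p,p}$ for non-integer $s>0$, and $H^{s,p}=F^s_{p,2}$ for $p>1$.

### Previous results

The acting functions are known in the following cases:

- $0<s<1$ (Bourdaud and Kateb; see [4]);
- Sobolev spaces of integer order (Marcus–Mizel, Dahlberg, Bourdaud; see [3, 6]);
- $1+1/p<s<n/p$, where only linear functions act unless one intersects with $L^\infty$ (Dahlberg, Bourdaud, Runst; see [10, 16]);
- $n=1$, $p>1$, $s>1+1/p$. Here Bourdaud, Moussai and Sickel [7, 8] proved that $f$ acts on $E=F^s$ or $B^s$ if and only if $f(0)=0$ and $f\in E_{\rm loc}(\mathbb R)$.

The survey of Bourdaud and Sickel [10] conjectures that for $s>1+1/p$ the last criterion describes the functions acting on $E\cap L^\infty(\mathbb R^n)$ in every dimension. For $n\ge2$ and fractional $s$, the sufficient conditions known to me lose regularity. For example, [5] assumes $f\in B^{s'}_{p,\infty,\rm loc}$ with $s'>s$. For $s=n/p$, a uniformly local necessary condition is known [1].

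For $1<s<1+1/p$ there are sufficient conditions, such as $f'\in L^\infty\cap\dot B^{1/p}_{p,\infty}$ for Besov spaces [15]; see also [14]. To my knowledge no characterization was known in this range, even for $H^s(\mathbb R)$.

Necessary conditions in Besov spaces are also the subject of [9]. I could not consult that paper, and it may overlap with some of the necessity statements below.

### New results

Let $M$ be the space of pointwise multipliers of $F^{s-1}(\mathbb R)$, with the operator norm. Write $\phi\in M_{\rm loc}$ if $\zeta\phi\in M$ for every $\zeta\in C_c^\infty(\mathbb R)$. Conditions on $f'$ include the requirement that $f$ be locally Lipschitz.

**Theorem 1.** Let $n\ge1$, $s>1$ and $(s,p)\neq(2,1)$.

- **(a)** $f$ acts on $F^s\cap L^\infty(\mathbb R^n)$ if and only if $f(0)=0$ and $f'\in M_{\rm loc}$.
- **(b)** If $s=n/p$ and $p>1$, then $f$ acts on $F^s(\mathbb R^n)$ if and only if $f(0)=0$ and $f'\in M$.
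- **(c)** If $s<n/p$, then $f$ acts on $F^s(\mathbb R^n)$ if and only if $f(0)=0$ and $\sup_{A\ge1}\|f'(A\,\cdot)\|_M<\infty$.

Outside cases (b) and (c) we have $F^s\subset L^\infty$, so (a) applies to $F^s$ itself. For $s>1+1/p$, the condition $f'\in M_{\rm loc}$ means $f\in F^s_{\rm loc}(\mathbb R)$. Thus (a) proves the conjecture for Triebel–Lizorkin spaces. For $s\le 1+1/p$, Lemma 5 describes $M$ by a trace inequality.

Sufficiency follows from an estimate which is known when $f$ has enough bounded derivatives (Adams–Frazier [2], Brezis–Mironescu [11]).

**Theorem 2.** Let $s>1$ and $(s,p)\ne(2,1)$. If $f(0)=0$ and $f'\in M$, then
$$\|f\circ g\|_{F^s(\mathbb R^n)}\le C\,\|f'\|_M\big(\|g\|_{F^s(\mathbb R^n)}+\|\nabla g\|_{sp}^s\big),\qquad C=C(n,s,p,q).$$

For Besov spaces the answer depends on the dimension.

**Theorem 3.** Let $s>1+1/p$ and $\mathcal B=B^s_{p,q}\cap L^\infty(\mathbb R^n)$.

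- **(i)** If $s>n/p$, or if $s=n/p$ and $q\le n-1$, then $f$ acts on $\mathcal B$ if and only if $f(0)=0$ and $f\in B^s_{p,q,\rm loc}(\mathbb R)$.
- **(ii)** If $s<n/p$, then $f$ acts on $\mathcal B$ if and only if $f(0)=0$ and $f\in B^s_{p,\min(p,q),\rm loc}(\mathbb R)$.
- **(iii)** If $s=n/p$ and $q>n-1$, some compactly supported $f\in B^s_{p,q}(\mathbb R)$ with $f(0)=0$ does not act on $\mathcal B$.

So the Besov conjecture fails exactly when $s<n/p$ and $q>p$, or $s=n/p$ and $q>n-1$. We do not identify the acting class in case (iii). We also do not treat $F^2_{1,q}$, or Besov spaces with $q\neq p$ and $s\le1+1/p$.

### Method

Dahlke, Hansen, Schneider and Sickel [12, §2.5 and §5] estimate products and powers in Kondratiev spaces by a four-step scheme. They localize dyadically around a singular set, rescale each piece, apply an unweighted fact, and sum.

We also localize dyadically, around a set that depends on the function: the level set $g^{-1}(y)$. Around each of its points we use the dyadic scales on which the rescaled $g$ is nearly affine. These neighbourhoods are automatically disjoint. The resulting bound (Lemma 1) is additive over lines, so it passes to $\mathbb R^n$.

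Several ingredients are borrowed. The splitting of scales in Section 4 is Hedberg's device. Lemma 4 uses the principal intervals of Muckenhoupt and Wheeden. Lemma 5 is a variant of the multiplier criteria of Strichartz and Maz'ya–Shaposhnikova [13]. The use of monotonicity intervals and $p$-variation in Section 7 goes back to Bourdaud, Kateb and [7, 8].

## 2. Notation and standard facts

From now on $s>1$. Put
$$\sigma=s-1,\qquad \tau=s-1/p,\qquad I(x,t)=[x-t,x+t].$$
Fix an integer $N>s$. Fix $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and set $\eta=\chi(2\,\cdot)$.

We write $\langle v\rangle_I$ for the mean of $v$ over $I$, and $v^*$ for the Hardy–Littlewood maximal function. We set $0\cdot\infty=0$. The inequality $|A-B|\le C$ means $A\le B+C$ and $B\le A+C$. Define
$$\operatorname{osc}(v,I)=\langle|v-\langle v\rangle_I|\rangle_I,\qquad d(v;x,t)=\langle|v-v(x)|\rangle_{I(x,t)},$$
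$$E_N(u;x,t)=\inf_{\deg P\le N}\|u-P\|_{L^\infty(I(x,t))}.$$
At a Lebesgue point $x$ of $v$, telescoping gives
$$d(v;x,t)\le3\sum_{j\ge0}\operatorname{osc}(v,I(x,2^{-j}t)).\tag{1}$$

We use freely the Sobolev embeddings, the Fatou property, and the equivalence $\|u\|_{F^s(\mathbb R)}\approx\|u\|_p+\|u'\|_{F^\sigma}$. We also use the following facts.

**(F1) Fubini property** [19, Theorem 4.4]. The quantity $\|u\|^p_{F^s(\mathbb R^n)}$ is equivalent to the sum over $i$ of the integrals of $\|u|_\ell\|^p_{F^s(\mathbb R)}$ over the lines $\ell$ parallel to $e_i$. By mollification and the Fatou property, finiteness of this sum implies $u\in F^s$.

**(F2) Polynomial approximation** [18, §3.5.1]. For bounded continuous $u$ on $\mathbb R$,
$$\|u\|_{F^s}\approx\|u\|_p+\|S_Nu\|_p,\qquad S_Nu(x)=\|t^{-s}E_N(u;x,t)\|_{L^q((0,\infty),dt/t)}.$$

**(F3) Means of differences** [18, §3.5.3]. For $0<\sigma<1$,
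$$\|v\|_{F^\sigma(\mathbb R)}\approx\|v\|_p+\|Dv\|_p,\qquad Dv(x)=\|t^{-\sigma}d(v;x,t)\|_{L^q((0,\infty),dt/t)}.$$
In (F2) and (F3), the range $t>1$ contributes at most $C\|u'\|_p$ and $C\|v\|_p$, respectively.

The case $q=\infty$ of (F3) gives, for $0<\alpha<1$ and $1\le r<\infty$,
$$\Big\|\sup_{I\ni\,\cdot}|I|^{-\alpha}\operatorname{osc}(v,I)\Big\|_r\lesssim\|v\|_{F^\alpha_{r,\infty}}.\tag{2}$$
From (1) and from the triangle inequality, respectively, we have almost everywhere
$$Dv(x)\approx\big\|\big(2^{-k\sigma}\operatorname{osc}(v,I(x,2^k))\big)_{k\in\mathbb Z}\big\|_{\ell^q},\tag{3}$$
$$\big|D(\phi v)-|v|\,D\phi\big|\le\|\phi\|_\infty Dv.\tag{4}$$

**(F4) Homogeneity and localization** ([19, Corollary 5.16], [18, §2.4.7]). Let $a>0$ and $0<\delta\le1$. If $u$ is supported in $[-2,2]^n$, then
$$\|u(\cdot/\delta)\|_{F^a}\approx\delta^{n/p-a}\|u\|_{F^a}.$$
If $\zeta\in C_c^\infty(\mathbb R)$ and $\sum_k\zeta(\cdot-k)=1$, then $\|v\|_{F^a}^p\approx\sum_k\|\zeta(\cdot-k)v\|_{F^a}^p$. Consequently
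$$\|\phi\|_M\approx\sup_{y}\|\eta(\cdot-y)\phi\|_M.$$

If $\sigma>1/p$, then $F^\sigma(\mathbb R)$ is an algebra, so $M$ consists of the functions that are uniformly locally in $F^\sigma$. In all cases $\|\phi\|_\infty\le\|\phi\|_M$, because $\|\phi^kv\|_p\lesssim\|\phi\|_M^k\|v\|_{F^\sigma}$ for every $k$.

**(F5) Known necessary conditions** ([4]; see also [10] and [16, §5.3.1]). Let $E=F^s(\mathbb R^n)$ or $B^s(\mathbb R^n)$. If $f$ acts on $E\cap L^\infty$, then $f(0)=0$ and $f$ is locally Lipschitz. If $f$ acts on $E$ and $E\not\subset L^\infty$, then $f(0)=0$ and $f$ is globally Lipschitz.

Moreover, by [6, Proposition 4] and translation invariance, if $f$ acts on $E$ there are a ball $U$ centred at $0$ and $c_1,c_2>0$ such that
$$\operatorname{supp}u\subset U,\quad\|u\|_E\le c_1\quad\Longrightarrow\quad\|f\circ u\|_E\le c_2.\tag{5}$$

## 3. Localization around a level set

For $0<\alpha<1$ put $\epsilon=2/(2+\alpha)$, so that $1<1/\epsilon<1+\alpha$. For $h\ge0$ define
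$$[h]_J=\langle h^\epsilon\rangle_J^{1/\epsilon},\qquad K_\alpha h(y)=\sum_{j\ge0}2^{-j\alpha}[h]_{I(y,2^{-j})}.$$
This is a version of the truncated Riesz potential. Taking $\epsilon<1$ lets us include $p=1$. For $g$ on $\mathbb R$, put
$$\mathcal E(g)=\|g\|_{F^s}^p+\|g'\|_{sp}^{sp}.$$

**Lemma 1.** Let $1<\kappa<2$ with $\kappa\le s$, and put $\alpha=\kappa-1$ and $r=sp/\kappa$. Suppose $\mathcal E(g)<\infty$, and set
$$\Lambda(x)=\sup_{I\ni x}\max\Big\{\langle|g'|\rangle_I,\ \big(|I|^{-\alpha}\operatorname{osc}(g',I)\big)^{1/\kappa}\Big\}.$$
Then $\int\Lambda^{sp}\lesssim\mathcal E(g)$. Moreover, there is $h\ge0$ with $\|h\|_r^r\lesssim\mathcal E(g)$ such that, for every Borel function $W\ge0$,
$$\int|g'(x)|^{sp}\,W(g(x))\,dx\lesssim\int (K_\alpha h)^r\,W\,dy.\tag{6}$$

*Proof.* Put $\theta=\alpha/\sigma\in(0,1]$. Then $1/r=\theta/p+(1-\theta)/(sp)$. Hölder's inequality for Littlewood–Paley pieces gives
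$$\|g'\|_{F^\alpha_{r,\infty}}\lesssim\|g'\|_{F^\sigma_{p,\infty}}^\theta\|g'\|_{sp}^{1-\theta}\lesssim\mathcal E(g)^{1/r}.$$
The first claim follows from (2) and the maximal theorem.

Let $X$ be the set of Lebesgue points of $g'$ at which $g'\ne0$. Since $g$ is locally absolutely continuous, $g(\mathbb R\setminus X)$ is a null set. Define
$$h(y)^r=\sum_{z\in X,\ g(z)=y}\frac{\Lambda(z)^{sp}}{|g'(z)|}.\tag{7}$$
By the area formula, $\int h^r\le\int\Lambda^{sp}$. By the same formula, (6) follows once we prove, for each $y$,
$$\sum_{x\in X,\ g(x)=y}|g'(x)|^{sp-1}\lesssim K_\alpha h(y)^r.\tag{8}$$

*Step 1: disjoint neighbourhoods.* Let $x\in X$ with $g(x)=y$, and put $m=|g'(x)|$. Let $\rho_x$ be the largest $\rho\le1/(2m)$ such that
$$d(g';x,t)\le m/12\qquad\text{for all }0<t\le\rho.$$
It is positive because $x$ is a Lebesgue point. For $|z-x|\le\rho_x$ we have
$$|g(z)-y-g'(x)(z-x)|\le m|z-x|/6.\tag{9}$$
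Hence $I(x,\rho_x)$ contains no other point of $g^{-1}(y)$. It follows that the intervals $I(x,\rho_x/2)$ are pairwise disjoint.

Define $h_x$ by (7), with $z$ restricted to $I(x,\rho_x/2)$. Then $\sum_xh_x^r\le h^r$.

*Step 2: one scale.* Let $t\le\rho_x/2$ and $I=I(x,t)$. By (9), $g(I)\subset I(y,2mt)$ and $|g(I)|\ge5mt/3$.

On $Z=\{z\in I:|g'(z)|>2m\}$ we have $|g'|\le2|g'-g'(x)|$. Thus $|g(Z)|\le\int_Z|g'|\le mt/3$.

So the points of $I(y,2mt)$ that have a preimage $z\in I\cap X$ with $|g'(z)|\le2m$ form a set of measure at least $mt$. Therefore
$$[h_x]_{I(y,2mt)}\gtrsim m^{-1/r}\inf_{I(x,t)}\Lambda^\kappa.\tag{10}$$

*Step 3: summation.* Put $t_j=2^{-j}\rho_x$. We claim that
$$m\lesssim\sum_{j\ge1}t_j^\alpha\inf_{I(x,t_j)}\Lambda^\kappa.\tag{11}$$
If $\rho_x<1/(2m)$, then $d(g';x,\rho_x)=m/12$ by continuity. In this case (11) follows from (1) and
$$\operatorname{osc}(g',I(x,t_j))\le(2t_j)^\alpha\inf_{I(x,t_{j+1})}\Lambda^\kappa.$$
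If $\rho_x=1/(2m)$, then $\Lambda\ge\langle|g'|\rangle_{I(x,\rho_x)}\ge m/2$ on $I(x,\rho_x)$, and the term $j=1$ suffices.

Since $2mt_j\le1/2$ for $j\geq 1$, (10) and (11) give
$$m\lesssim m^{1/r-\alpha}\sum_{j\ge1}(mt_j)^\alpha[h_x]_{I(y,2mt_j)}\lesssim m^{1/r-\alpha}K_\alpha h_x(y).$$
That is, $m^{sp-1}\lesssim K_\alpha h_x(y)^r$.

Minkowski's inequality in $\ell^{r/\epsilon}$ gives $\|([h_x]_J)_x\|_{\ell^r}\le[h]_J$ for every interval $J$. Hence $\|(K_\alpha h_x(y))_x\|_{\ell^r}\le K_\alpha h(y)$, which proves (8). ∎

By (F1), Theorem 2 follows by integrating over lines the one-dimensional estimate
$$\|f\circ g\|_{F^s(\mathbb R)}^p\lesssim\mathcal E(g)\qquad\text{when }f(0)=0,\ \|f'\|_M\le1.\tag{12}$$
The hypotheses of Theorem 2 imply $s>1+1/p$ or $s<2$. We treat these two ranges in turn.

## 4. Proof of Theorem 2 for $s>1+1/p$

Here $F^s(\mathbb R)\subset C^1$. Put $R(x,t)=\int_{I(x,t)}|g'(z)-g'(x)|\,dz$.

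**Lemma 2.** If $f$ is $L$-Lipschitz and $g\in C^1(\mathbb R)$, then
$$E_{N^2}(f\circ g;x,t)\le2L\,E_N(g;x,t)+E_N\big(f;g(x),2R(x,t)\big)+E_N\big(f;g(x),2|g'(x)|t\big).$$

*Proof.* Let $\lambda=\sup_{I(x,t)}|g-g(x)|$; we may assume $\lambda>0$. Let $P$ be a best polynomial approximation of degree at most $N$ to $g$ on $I(x,t)$, with error $e$. The polynomial
$$\widetilde P=g(x)+\frac{\lambda}{\lambda+e}\,(P-g(x))$$
maps $I(x,t)$ into $I(g(x),\lambda)$, and $|\widetilde P-g|\le2e$ on $I(x,t)$.

Let $Q$ be a best approximation of degree at most $N$ to $f$ on $I(g(x),\lambda)$. Then $\deg(Q\circ\widetilde P)\le N^2$, and on $I(x,t)$
$$|f\circ g-Q\circ\widetilde P|\le2Le+E_N(f;g(x),\lambda).$$
Finally, $\lambda\le2\max\{R(x,t),|g'(x)|t\}$, and $E_N$ increases with the radius. ∎

Let $f$ be as in (12). For each $a\in\mathbb R$ there is $f_a$ with $\|f_a\|_{F^s}\lesssim1$ such that $f-f_a$ is constant on $I(a,5)$. Indeed, put $v=\chi((\cdot-a)/5)f'$ and take the compactly supported primitive of $v-v(\cdot-20)$.

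Set $W(y)=\|t^{-s}E_N(f;y,t)\|^p_{L^q((0,1),dt/t)}$. By (F2), uniformly in $a$,
$$\int_{I(a,1)}W\lesssim1,\qquad E_N(f;a,t)\lesssim t^\tau\quad(0<t\le1).\tag{13}$$
For the second bound, note that $S_Nf_a\gtrsim t^{-s}E_N(f;a,t)$ on $I(a,t)$.

Since $\tau>1$, we have $s/\tau=1+1/(p\tau)<\min(2,s)$. Choose $\kappa$ with
$$s/\tau<\kappa<\min(2,s),$$
and take $\Lambda,h,\alpha,r$ from Lemma 1. By (1), $R(x,t)\lesssim(t\Lambda(x))^\kappa$. Also $|g'(x)|\le\Lambda(x)$.

Choose $c>0$ so small that both radii in Lemma 2 are at most $1$ when $t\le c/\Lambda(x)$. For such $t$, the middle term of Lemma 2 is $\lesssim(t\Lambda(x))^{\kappa\tau}$ by (13). For larger $t$ we use instead
$$E_{N^2}(f\circ g;x,t)\le\int_{I(x,t)}|g'|\le2t\Lambda(x).$$
Because $1<s<\kappa\tau$, integration in $t$ gives
$$S_{N^2}(f\circ g)\lesssim S_Ng+\Lambda^s+|g'|^s\,W(g)^{1/p}.$$
The first two terms have $L^p$ norm $\lesssim\mathcal E(g)^{1/p}$.

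For the third term, note that $\kappa\tau>s$ is equivalent to $\alpha r>1$. Since $[h]_{I(y,2^{-j})}\le2^{j/r}\|h\|_{L^r(I(y,1))}$, we get $K_\alpha h(y)^r\lesssim\int_{I(y,1)}h^r$. By (6) and (13),
$$\int|g'|^{sp}W(g)\lesssim\|h\|_r^r\lesssim\mathcal E(g).$$
Together with $|f\circ g|\le|g|$ and (F2) for the degree $N^2$, this proves (12). ∎

## 5. Proof of Theorem 2 for $1<s<2$

In this section $0<\sigma<1$ and $K=K_\sigma$. The first lemma is two-sided, so it will also give necessity.

**Lemma 3.** Let $f$ be $L$-Lipschitz, and let $\phi$ be a Borel representative of $f'$ with $|\phi|\le L$. If $g$ is locally absolutely continuous, then almost everywhere
$$\big|D((f\circ g)')-|g'|^s\,(D\phi)\circ g\big|\le CL\,Dg'.$$

*Proof.* We use the representative $(f\circ g)'=\phi(g)g'$. Fix a Lebesgue point $x$ of $g'$. After a reflection we may assume $m=g'(x)\ge0$. Put
$$y=g(x),\qquad I=I(x,t),\qquad\Phi=|\phi-\phi(y)|,\qquad R=\int_I|g'-m|.$$
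We have $0\le\Phi\le2L$, $\ 0\le|g'|-g'\le2|g'-m|$, and $|g(x\pm t)-(y\pm mt)|\le R$. Hence
$$\begin{aligned}\int_I|\phi(g)g'-\phi(y)m|&=\int_I\Phi(g)|g'|+O(LR)=\int_I\Phi(g)g'+O(LR)\\&=\int_{g(x-t)}^{g(x+t)}\Phi+O(LR)=\int_{I(y,mt)}\Phi+O(LR).\end{aligned}$$
Dividing by $2t$,
$$\big|d((f\circ g)';x,t)-m\,d(\phi;y,mt)\big|\le CL\,d(g';x,t),$$
where the second term is $0$ if $m=0$. Multiply by $t^{-\sigma}$ and take the $L^q(dt/t)$ norm. ∎

**Lemma 4.**

- **(a)** For $v\in F^\sigma(\mathbb R)$ there is $h\ge0$ with $|v|\le Kh$ a.e. and $\|h\|_p\lesssim\|v\|_{F^\sigma}$.
- **(b)** For $h\ge0$ with $\|h\|_p\le1$ there is $u\ge0$ with $Kh\lesssim u$ and $\|u\|_{F^\sigma}\lesssim1$, such that $w=1+u$ satisfies
$$\langle w\rangle_J\lesssim\inf_Jw\qquad\text{for every interval }J.\tag{14}$$

*Proof.* (a) Put $h_0(z)=\int_{I(z,2)}|v|+\sup_{I\ni z}|I|^{-\sigma}\operatorname{osc}(v,I)$. By (1), at Lebesgue points,
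$$|v(x)|\lesssim\sum_{j\ge0}2^{-j\sigma}\inf_{I(x,2^{-j})}h_0\le Kh_0(x).$$
Take $h=Ch_0$ and use (2).

(b) Let $\mathcal D$ be the family of dyadic intervals of length at most $1$. Define $\mathcal S\subset\mathcal D$ recursively. It contains all dyadic intervals of length $1$. With each $Q$, it contains the maximal dyadic $Q'\subset Q$ such that $[h]_{Q'}>2[h]_Q$. Then
$$\sum_{Q\in\mathcal S}[h]_Q1_Q\le2\big((h^\epsilon)^*\big)^{1/\epsilon},$$
and the right side has $L^p$ norm $\lesssim1$ because $p/\epsilon>1$.

Choose $|Q|^{-1}$-Lipschitz functions $\omega_Q$ with $1_{3Q}\le\omega_Q\le1_{5Q}$, and put
$$u=\sum_{Q\in\mathcal S}|Q|^\sigma[h]_Q\,\omega_Q.$$

*Lower bound.* Each $J\in\mathcal D$ satisfies $[h]_J\le2[h]_Q$, where $Q$ is the smallest member of $\mathcal S$ containing $J$. Also $\sum_{J\in\mathcal D,\,J\subset Q}|J|^\sigma1_{3J}\lesssim|Q|^\sigma1_{3Q}$. Therefore
$$Kh\lesssim\sum_{J\in\mathcal D}|J|^\sigma[h]_J1_{3J}\lesssim u.$$

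*Norm bound.* We always have $d(\omega_Q;x,t)\le\min(1,t/|Q|)$. For $x\notin10Q$, it vanishes unless $t\gtrsim\operatorname{dist}(x,Q)$, and it is $\lesssim|Q|/t$. Hence
$$|Q|^\sigma(\omega_Q+D\omega_Q)\lesssim(1_Q^*)^s.$$
By (F3) and the Fefferman–Stein maximal inequality in $L^{sp}(\ell^s)$,
$$\|u\|_{F^\sigma}\lesssim\Big\|\sum_{\mathcal S}[h]_Q(1_Q^*)^s\Big\|_p\lesssim\Big\|\sum_{\mathcal S}[h]_Q1_Q\Big\|_p\lesssim1.$$

*Proof of (14).* If $|J|\ge1$, then $\langle w\rangle_J\le1+\|u\|_p\lesssim1$. Now let $|J|<1$ and $y\in J$. If $5Q$ meets $J$, then $Q\subset I(y,4\max(|Q|,|J|))$.

The intervals with $|Q|\ge|J|$ contribute to $\langle u\rangle_J$ at most
$$C\sum_{j\ge0}2^{-j\sigma}[h]_{I(y,2^{2-j})}\lesssim1+Kh(y).$$
For the smaller intervals we sum one generation at a time, using $1<1/\epsilon<s$. They contribute at most
$$\frac C{|J|}\sum_Q|Q|^{s-1/\epsilon}\Big(\int_Qh^\epsilon\Big)^{1/\epsilon}\lesssim|J|^\sigma[h]_{I(y,4|J|)}\lesssim1+Kh(y).$$
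Since $1+Kh(y)\lesssim w(y)$, (14) follows. ∎

**Lemma 5.** $\ \|\phi\|_M\approx\|\phi\|_\infty+\sup\{\|Kh\cdot D\phi\|_p:\ h\ge0,\ \|h\|_p\le1\}$.

*Proof.* By (F3) and (4), $\|\phi\|_M$ is equivalent to $\|\phi\|_\infty+\sup\{\|v\,D\phi\|_p:\|v\|_{F^\sigma}\le1\}$. Now apply the two parts of Lemma 4. ∎

To prove (12), apply Lemma 1 with $\kappa=s$, $r=p$ and $W=(D\phi)^p$, where $\phi=f'$. By Lemma 5,
$$\int|g'|^{sp}\,(D\phi)(g)^p\lesssim\|Kh\cdot D\phi\|_p^p\lesssim\mathcal E(g).$$
Lemma 3 then gives $\|D((f\circ g)')\|_p^p\lesssim\mathcal E(g)$. Also $|f\circ g|\le|g|$ and $|(f\circ g)'|\le|g'|$. This proves (12) and completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 1

Write $f_A=f(A\,\cdot)/A$, so that $f_A'=f'(A\,\cdot)$.

### Sufficiency

(a) Let $g\in F^s\cap L^\infty$. Replace $f(y)$ by $\int_0^y\zeta f'$, where $\zeta\in C_c^\infty$ equals $1$ on $[-\|g\|_\infty,\|g\|_\infty]$. This does not change $f\circ g$, and now $f'\in M$.

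Let $g_j$ be the Littlewood–Paley pieces of $g$, and put $H=\sup_j2^{j\sigma}|\nabla g_j|\in L^p$. Then
$$|\nabla g|\lesssim\sum_j\min(2^j\|g\|_\infty,2^{-j\sigma}H)\lesssim\|g\|_\infty^{\sigma/s}H^{1/s}.$$
So $\nabla g\in L^{sp}$, and Theorem 2 applies.

(b) Here $F^s(\mathbb R^n)\subset W^{1,n}=W^{1,sp}$, so Theorem 2 applies.

(c) Suppose first that $\nabla g\in L^{sp}$. Since $f\circ g=Af_A(g/A)$, Theorem 2 gives
$$\|f\circ g\|_{F^s}\le C_f\big(\|g\|_{F^s}+A^{1-s}\|\nabla g\|_{sp}^s\big).$$
Let $A\to\infty$. For general $g\in F^s$, apply the result to mollifications of $g$ and use the Fatou property.

### Test functions

For necessity we construct a function whose speed at height $y$ is a prescribed potential.

**Lemma 6.** Let $1<s<2$, and let $h\ge0$ with $\|h\|_p\le1$. There is $g$ supported in $[-2,2]$, with $\|g\|_{F^s(\mathbb R)}\lesssim1$, such that for every Borel function $W\ge0$,
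$$\int_{-1}^1(Kh)^p\,W\,dy\lesssim\int|g'|^{sp}\,W(g)\,dx.$$

*Proof.* Take $w$ from Lemma 4(b), and put $\psi(y)=\int_0^yw^{-1/\tau}$. By (14) and Jensen's inequality,
$$|\psi(J)|\approx|J|\,\langle w\rangle_J^{-1/\tau}\qquad\text{for every interval }J.\tag{15}$$
In particular $|\psi(J)|\approx|J|$ when $|J|\ge1$. Also, by (14) and (15),
$$|\psi(J')|\approx|\psi(J)|\qquad\text{if }J'\subset J\text{ and }|J'|\ge|J|/4.\tag{16}$$

Thus $\psi$ is an increasing bijection of $\mathbb R$ with $\psi'>0$ a.e. Its inverse $\gamma$ is locally absolutely continuous, and
$$\gamma(0)=0,\qquad\gamma'=w(\gamma)^{1/\tau}\ge1,\qquad\sup_x\langle\gamma'\rangle_{I(x,1)}\lesssim1.$$

We first show that $\|D\gamma'\|_p\lesssim1$. Let $I=\psi(J)$ and $A=\langle w\rangle_J$. By (14), $A/w$ is bounded on $J$. Hence
$$\int_I|\gamma'-A^{1/\tau}|\,dx=\int_J|1-(A/w)^{1/\tau}|\,dy\lesssim A^{-1}|J|\operatorname{osc}(w,J).$$
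Using (15), (14) and $s/\tau-1=1/(p\tau)$, we obtain for $y\in J$
$$|I|^{-\sigma}\operatorname{osc}(\gamma',I)\lesssim w(y)^{1/(p\tau)}\,|J|^{-\sigma}\operatorname{osc}(w,J).\tag{17}$$

Fix $x=\psi(y)$. For $k\in\mathbb Z$, let $j$ be the least integer with $\psi(I(y,2^j))\supset I(x,2^k)$. By minimality, one half of $I(y,2^{j-1})$ has an image of length less than $2^k$. So (16) gives $|\psi(I(y,2^j))|\approx2^k$. In particular, each $j$ arises from a bounded number of values of $k$.

Now (3) and (17) give $D\gamma'(x)\lesssim w(y)^{1/(p\tau)}Dw(y)$ a.e. Since $dx=w^{-1/\tau}dy$, it follows that
$$\|D\gamma'\|_p\lesssim\|Dw\|_p\lesssim1.$$

Set $g=\chi\gamma$. We have $\gamma'(x)\le\langle\gamma'\rangle_{I(x,1)}+d(\gamma';x,1)\lesssim1+D\gamma'(x)$, and $D\chi\in L^p\cap L^\infty$. By (4), $\|\chi\gamma'\|_{F^\sigma}\lesssim1$. The function $\chi'\gamma$ is bounded in $W^{1,p}\subset F^\sigma$. Hence $\|g\|_{F^s}\lesssim1$.

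Finally, $\gamma([-1,1])\supset[-1,1]$ and $sp-1=p\tau$. Therefore
$$\int_{-1}^1|g'|^{sp}W(g)\,dx\ge\int_{-1}^1w^pW\,dy\gtrsim\int_{-1}^1(Kh)^pW\,dy.\qquad∎$$

Let $\mathcal T$ be the set of all $g\in F^s(\mathbb R)$ supported in $[-2,2]$ with $\|g\|_{F^s}\le C_0$. Here $C_0=C_0(s,p,q)$ is large enough that $\mathcal T$ contains $x\chi(x)$ and, if $s<2$, the functions of Lemma 6.

**Lemma 7.** Let $(s,p)\ne(2,1)$, and let $f$ be $L$-Lipschitz. If $f\circ g\in F^s(\mathbb R)$ for all $g\in\mathcal T$, then $\eta f'\in M$. Moreover,
$$\|\eta f'\|_M\lesssim L+\sup_{g\in\mathcal T}\|f\circ g\|_{F^s}.$$

*Proof.* If $s>1+1/p$, take $g=x\chi(x)$. Then $\eta f'=\eta\,(f\circ g)'$, and $F^\sigma$ is an algebra.

Now let $s<2$ and $\phi=f'$. For $h\ge0$ with $\|h\|_p\le1$, take $g$ from Lemma 6. By (4), $D(\eta\phi)\le\eta D\phi+CL$. Lemmas 6 and 3 give
$$\|Kh\cdot D(\eta\phi)\|_p\lesssim L+\big\||g'|^s(D\phi)\circ g\big\|_p\lesssim L+\|f\circ g\|_{F^s}<\infty.$$
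The left side is bounded uniformly in $h$. Otherwise, choose $h_k$ for which it exceeds $4^k$. Since $K$ is monotone and homogeneous, it would be infinite for $h=\sum_{k\ge1}2^{-k}h_k$. Both claims now follow from Lemma 5. ∎

### Necessity

For $g\in\mathcal T$ put $\tilde g(x)=g(x_1)\chi(x_2)\cdots\chi(x_n)$. By (F1),
$$\|\tilde g\|_{F^s}+\|\tilde g\|_\infty\lesssim1,\qquad\|f\circ g\|_{F^s(\mathbb R)}\lesssim\|f\circ\tilde g\|_{F^s(\mathbb R^n)}.$$
In each case, (F5) supplies $f(0)=0$ and the Lipschitz condition.

(a) Every $f_A$ acts on $F^s\cap L^\infty$. The functions in $\mathcal T$ are uniformly bounded, so local Lipschitz continuity suffices to apply Lemma 7. Thus $\eta f'(A\,\cdot)\in M$ for every $A$. Since $M$ is invariant under each fixed dilation, $f'\in M_{\rm loc}$.

(b) Put $\theta_k(x)=k^{-1}\sum_{j=k+1}^{2k}\chi(2^j|x|)$. This function equals $1$ near $0$, and its support shrinks to $0$. The atomic decomposition theorem and $sp=n$ give
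$$\|\theta_k\|_{F^s}\lesssim k^{-1}\Big\|\sum_{j=k+1}^{2k}2^{js}1_{\{|x|\le2^{1-j}\}}\Big\|_p\lesssim k^{1/p-1}\to0.$$

Given $a\in\mathbb R$, choose $\theta=\theta_k$ supported in $U$ with $\|a\theta\|_{F^s}\le c_1/2$. Then choose $\delta\le1$ so that $\theta=1$ on $[-2\delta,2\delta]^n$. By (F4) there is $c>0$, independent of $a$, $\delta$ and $g\in\mathcal T$, such that $\|c\,\tilde g(\cdot/\delta)\|_{F^s}\le c_1/2$.

With $f^a(y)=f(a+cy)-f(a)$ we have
$$(f^a\circ\tilde g)(\cdot/\delta)=f\circ\big(a\theta+c\,\tilde g(\cdot/\delta)\big)-f\circ(a\theta).$$
By (5) and (F4), $\|f^a\circ\tilde g\|_{F^s}\lesssim c_2$. Lemma 7 bounds $\|\eta f'(a+c\,\cdot)\|_M$ uniformly in $a$. By (F4), $f'(c\,\cdot)\in M$, and hence $f'\in M$.

(c) Fix a small $c>0$. For $A\ge1$ define $\delta$ by $A\delta^{n/p-s}=c$. By (F4), (5) applies to $A\tilde g(\cdot/\delta)$ for all $g\in\mathcal T$. Using (F4) again, $\|f_A\circ\tilde g\|_{F^s}\lesssim c_2/c$. Lemma 7 gives
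$$C_1:=\sup_{A\ge1}\|\eta f'(A\,\cdot)\|_M<\infty.$$

Let $v\in F^\sigma(\mathbb R)$ have compact support. Choose $A'\ge1$ so that $v(A'\cdot)$ is supported in $[-1/2,1/2]$. Then
$$f'(A\,\cdot)\,v=\big[\eta\,f'(AA'\cdot)\,v(A'\cdot)\big](\cdot/A').$$
Two applications of homogeneity give $\|f'(A\,\cdot)v\|_{F^\sigma}\lesssim C_1\|v\|_{F^\sigma}$. Localization removes the restriction on the support of $v$. This proves Theorem 1. ∎

## 7. Proof of Theorem 3

Here $\tau>1$, and constants may depend on $f$ and $g$. Let $E^i_N$ and $R^i$ denote $E_N$ and $R$ taken along the direction $e_i$. We have
$$\|u\|_{B^s(\mathbb R^n)}\approx\|u\|_p+\sum_{i=1}^n\big\|\big(2^{js}\|E_N^i(u;\cdot,2^{-j})\|_p\big)_{j\in\mathbb Z}\big\|_{\ell^q}.\tag{18}$$
The inequality $\lesssim$ follows from the characterization by differences in the coordinate directions [17, §2.5.13], since
$$|\Delta_{te_i}^{N+1}u(x)|\le2^{N+1}E^i_N(u;x,(N+1)|t|).$$
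The reverse inequality follows by summing over the Littlewood–Paley pieces $u_m$. By Taylor's formula and Bernstein's inequality, these satisfy
$$\|E^i_N(u_m;\cdot,t)\|_p\lesssim\min\{(2^mt)^{N+1},2^mt\}\,\|u_m\|_p.$$

The same argument shows that, for smooth functions $u_m$,
$$\sum_{m\ge0}u_m\in B^s\quad\text{if}\quad\|\partial^\beta u_m\|_p\lesssim2^{m(|\beta|-s)}c_m\ \text{ for }|\beta|\le N+1,\ \text{ with }c\in\ell^q.\tag{19}$$

For $f$ on $\mathbb R$, put $a_l=2^{ls}\|E_N(f;\cdot,2^{-l})\|_p$ for $l\in\mathbb Z$.

### Sufficiency

Let $g\in\mathcal B$ be nonzero, with Littlewood–Paley pieces $g_m$. Put $b_m=2^{ms}\|g_m\|_p$, with $g_m=0$ for $m<0$. Then $b\in\ell^q$. Since $s>1+1/p$, the series $\sum g_m$ converges in $C^1$ on almost every line parallel to $e_i$.

After a cutoff we may assume $f\in B^s(\mathbb R)$, so $a\in\ell^q$. In case (ii) we may also assume $a\in\ell^p$. Then $f$ is Lipschitz. Moreover $E_N(f;y,t)\lesssim t^\tau$ for all $y$ and $t$, because
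$$t\,E_N(f;y,t)^p\le\|E_N(f;\cdot,2t)\|_p^p\lesssim t^{sp}.$$

Fix $i$, apply Lemma 2 on lines, and use (18). The first term of Lemma 2 is controlled by $\|g\|_{B^s}$.

*The second term.* Interpolating between $L^p$ and $L^\infty$ gives $2^{ms/\tau}\|g_m\|_{p\tau}\lesssim b_m^{1/\tau}$. Also
$$\|R^i(\cdot,t)\|_{p\tau}\lesssim\sum_m\min\{(2^mt)^2,2^mt\}\,\|g_m\|_{p\tau}.$$
Since $1<s/\tau<2$, the sequence $2^{js/\tau}\|R^i(\cdot,2^{-j})\|_{p\tau}$ lies in $\ell^{q\tau}$. Equivalently, $2^{js}\|R^i(\cdot,2^{-j})^\tau\|_p$ lies in $\ell^q$, as required.

*The third term.* It remains to show $T\in\ell^q$, where
$$T_j=2^{js}\big\|E_N(f;g,2^{1-j}|\partial_ig|)\big\|_p.$$
On each line, count the components of $\{\partial_ig\ne0\}$ that meet $\{2^{k-2}<|\partial_ig|\le2^{k-1}\}$. Let $\nu_k$ be the integral of this number over all lines, and put $\mu_k=2^{k(sp-1)}\nu_k$. Since $g$ is injective on each component, the change of variables $y=g$ gives
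$$T_j^p\lesssim\sum_{k\in\mathbb Z}\mu_k\,a_{j-k}^p.\tag{20}$$

Call $l$ *admissible* for $k$ if $\sum_{m<l}\|\partial_ig_m\|_\infty\le2^{k-4}$. Each counted component has a finite endpoint, because $g$ is in $L^p$ on the line, and $\partial_ig$ vanishes there. So, for admissible $l$, the tail $\sum_{m\ge l}\partial_ig_m$ has an increment of size at least $2^{k-3}$ in the closure of each counted component.

The $p$-variation of a smooth function $v$ on a line satisfies $V_p(v)^p\lesssim\int|v|^{p-1}|v'|$; this follows by comparing the increments of $v$ with those of $v|v|^{p-1}$. Hence the integral of $V_p(\partial_ig_m)^p$ over all lines is $\lesssim2^{m(p+1)}\|g_m\|_p^p$. Minkowski's inequality now gives, for admissible $l$,
$$\mu_k^{1/p}\lesssim\sum_{m\ge l}2^{(k-m)(\tau-1)}b_m.\tag{21}$$

Since $\|\partial_ig_m\|_\infty\lesssim2^m$, the choice $l=k-C$ is always admissible. Thus $\mu\in\ell^{q/p}$.

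If $q\le p$, then $\ell^{q/p}$ is a convolution algebra, so (20) gives $T\in\ell^q$. If $q>p$ and $a\in\ell^p$, Young's inequality gives the same conclusion. This proves sufficiency in (ii), and in (i) when $q\le p$. For the rest of (i), it suffices by Young's inequality to show that $\mu\in\ell^1$.

*The case $s>n/p$.* We have $\|\partial_ig_m\|_\infty\lesssim2^{m(1-\delta)}$ for some $\delta\in(0,1)$. For $k\ge0$ take $l=\lfloor k/(1-\delta)\rfloor-C$. For $k<0$ take $l=0$. By (21), $\mu_k$ decays exponentially as $|k|\to\infty$.

*The case $s=n/p$, $q\le n-1$.* Fix $0<\delta<\min(1,\tau-1)$, and put $\beta_l=\sup_m2^{-\delta|l-m|}b_m$. Then $\beta\in\ell^{n-1}(\mathbb Z)$, and consecutive ratios of $2^l\beta_l$ lie in $[2^{1-\delta},2^{1+\delta}]$. By Bernstein's inequality,
$$\sum_{m<l}\|\partial_ig_m\|_\infty\le C2^l\beta_l.$$
Let $l=l(k)$ be the largest integer with $C2^l\beta_l\le2^{k-4}$. It is admissible and satisfies $2^{k-l}\approx\beta_l$. Each $l$ therefore arises from a bounded number of values of $k$. By (21),
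$$\mu_k^{1/p}\lesssim2^{(k-l)(\tau-1)}\beta_l\approx\beta_l^\tau.$$
Since $p\tau=n-1$, we get $\sum_k\mu_k\lesssim\sum_l\beta_l^{n-1}<\infty$.

### Necessity and the counterexample

For $A\geq 1$, choose $G\in C_c^\infty(\mathbb R^n)$ with $G(x)=x_1$ on $[-A-1,A+1]^n$. If $f$ acts, then $f\circ G\in B^s$ for every $A$, so $f\in B^s_{\rm loc}(\mathbb R)$. With (F5), this finishes (i), and also (ii) when $q\le p$.

For the remaining cases take $0<\lambda_k\le1$ and integers $P_k\ge0$, and put
$$g(x)=\sum_{k\ge1}\lambda_k\sum_{\nu=1}^{P_k}G(2^k(x-x_{k,\nu})),\qquad c_k=\lambda_kP_k^{1/p}2^{k(s-n/p)}.$$
Choose the centres so that the supports are at mutual distance at least $1$. By (19), $g\in\mathcal B$ whenever $c\in\ell^q$.

Let $\Omega_j=2^{js}\|E_N^1(f\circ g;\cdot,2^{-j})\|_p$. On the cube $x_{k,\nu}+2^{-k}[-A,A]^n$, and for $j\ge k$,
$$E^1_N(f\circ g;x,2^{-j})=E_N(f;g(x),\lambda_k2^{k-j}).$$
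Integrating over these cubes gives
$$\Omega_j^p\gtrsim2^{jsp}\sum_{k=1}^j\frac{P_k2^{-kn}}{\lambda_k}\int_{|y|\le A\lambda_k}E_N(f;y,\lambda_k2^{k-j})^p\,dy.\tag{22}$$

*Case (ii) with $q>p$.* Suppose that $f$ acts. Let $\zeta\in C_c^\infty$ equal the identity on a given interval around $0$. By the sufficiency part $\zeta$ acts, so $f\circ\zeta$ acts. We may therefore assume that $f$ is Lipschitz and supported in $[-A+1,A-1]$ for some $A$.

With $\lambda_k=1$, (22) becomes
$$\Omega_j^p\gtrsim\sum_{k=1}^jc_k^p\,a_{j-k}^p.$$
Given a nonnegative $e\in\ell^{q/p}(\mathbb N)$, take $P_k=\lceil e_k2^{k(n-sp)}\rceil$. Then $e_k\le c_k^p\le e_k+2^{-k(n-sp)}$. So $c\in\ell^q$, and hence $\Omega\in\ell^q$.

Thus convolution with $(a_l^p)_{l\ge0}$ maps $\ell^{q/p}(\mathbb N)$ into itself. By the closed graph theorem it is bounded. Testing it on the indicator of $\{1,\dots,2J\}$ bounds $\sum_{l=0}^Ja_l^p$ uniformly in $J$. For $l<0$ we have $a_l\lesssim2^{l\sigma}\|f'\|_p$. Hence $a\in\ell^p$, that is, $f\in B^s_{p,p}(\mathbb R)$.

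*Case (iii).* Since $q>n-1$, we can choose $\theta\in(1/q,1/(n-1))$ so close to $1/q$ that
$$\frac{1-\theta(n-1)}p-\theta>-\frac1q.\tag{23}$$
Take a nonzero $\omega\in C_c^\infty((1,2))$, and put
$$f(y)=\sum_{l\ge1}l^{-\theta}\,2^{-l\tau}\,\omega(2^ly).$$
This function has compact support and $f(0)=0$. By (19), $f\in B^s_{p,q}(\mathbb R)$.

If $0<t\le1$ and $|y|\le t/2$, then $I(y,t)$ contains an interval $[2^{-l},2^{1-l}]$ with $2^{-l}\approx t$. Since $\omega$ is not a polynomial on $[1,2]$,
$$E_N(f;y,t)\gtrsim t^\tau(\log(2/t))^{-\theta}.$$

Take $A=1$, $P_k=1$ and $\lambda_k=k^{-\theta}$. Then $c_k=k^{-\theta}$, so $g\in\mathcal B$. For $k\le j$, the radius $t=\lambda_k2^{k-j}$ lies in $[2^{-j},\lambda_k]$. Using $p\tau+1=sp=n$ in (22), we obtain
$$\Omega_j^p\gtrsim j^{-\theta p}\sum_{k=1}^j\lambda_k^{n-1}\gtrsim j^{\,1-\theta(n-1)-\theta p}.$$
By (23), $\Omega\notin\ell^q$. Hence $f\circ g\notin B^s$ by (18). ∎

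## References

1. S. E. Allaoui, G. Bourdaud, *Composition dans les espaces de Besov critiques*, Ann. Fac. Sci. Toulouse Math. 25 (2016).
2. D. R. Adams, M. Frazier, *Composition operators on potential spaces*, Proc. Amer. Math. Soc. 114 (1992), 155–165.
3. G. Bourdaud, *Le calcul fonctionnel dans les espaces de Sobolev*, Invent. Math. 104 (1991), 435–446.
4. G. Bourdaud, *Fonctions qui opèrent sur les espaces de Besov et de Triebel*, Ann. Inst. H. Poincaré Anal. Non Linéaire 10 (1993), 413–422.
5. G. Bourdaud, *Une propriété de composition dans l'espace $H^s$ (II)*, C. R. Math. Acad. Sci. Paris 342 (2006), 243–246.
6. G. Bourdaud, *An introduction to composition operators in Sobolev spaces*, arXiv:2204.01118.
7. G. Bourdaud, M. Moussai, W. Sickel, *Composition operators on Lizorkin–Triebel spaces*, J. Funct. Anal. 259 (2010), 1098–1128.
8. G. Bourdaud, M. Moussai, W. Sickel, *Composition operators acting on Besov spaces on the real line*, Ann. Mat. Pura Appl. 193 (2014), 1519–1554.
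9. G. Bourdaud, M. Moussai, W. Sickel, *A necessary condition for composition in Besov spaces*, Complex Var. Elliptic Equ. 65 (2020).
10. G. Bourdaud, W. Sickel, *Composition operators on function spaces with fractional order of smoothness*, RIMS Kôkyûroku Bessatsu B26 (2011), 93–132.
11. H. Brezis, P. Mironescu, *Gagliardo–Nirenberg, composition and products in fractional Sobolev spaces*, J. Evol. Equ. 1 (2001), 387–404.
12. S. Dahlke, M. Hansen, C. Schneider, W. Sickel, *Properties of Kondratiev spaces*, arXiv:1911.01962.
13. V. Maz'ya, T. Shaposhnikova, *Theory of Sobolev Multipliers*, Springer, 2009.
14. M. Moussai, *Composition operator on the space of functions Triebel–Lizorkin and bounded variation type*, Acta Math. Univ. Comenianae 81 (2012), 171–183.
15. M. Moussai, *Composition operators on Besov spaces in the limiting case $s=1+1/p$*, Studia Math. 241 (2018), 1–15.
16. T. Runst, W. Sickel, *Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations*, de Gruyter, 1996.
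17. H. Triebel, *Theory of Function Spaces*, Birkhäuser, 1983.
18. H. Triebel, *Theory of Function Spaces II*, Birkhäuser, 1992.
19. H. Triebel, *The Structure of Functions*, Birkhäuser, 2001.
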